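\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\title[Prosolvable Free Factors]{Homology of Solvable Covers and Recognition of Free Factors}
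\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a word in a free group $F$ whose values are uniformly distributed in every finite \emph{solvable} group is primitive. The same holds for tuples of words, and groups of Fitting height at most four suffice. The main step is to show that a finitely generated subgroup which is not a free factor fails to inject in the homology of some finite solvable cover. Combining this with continuous derivations, we prove that every free factor of the prosolvable completion of $F$ meets $F$ in a free factor, and that surface words are determined by their distributions in finite solvable groups. This strengthens results of Puder--Parzanchevski, Wilton and Ascari--Fruchter, which require non-solvable quotients.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a free group of finite rank $r$. A tuple of words $w_1,\dots,w_k\in F$ defines a map $G^r\to G^k$ for every group $G$, and one may ask what these maps reveal about the tuple as $G$ ranges over a class of finite groups. The simplest possible behaviour is the following.

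\begin{definition}
A tuple $w_1,\dots,w_k\in F$ is \emph{uniform} on a finite group $G$ if all fibres of the word map $G^r\to G^k$ have the same cardinality.
\end{definition}

A tuple which extends to a basis of $F$ is uniform on every finite group. Puder and Parzanchevski proved the converse in \cite{PP}, using only the symmetric groups. Wilton gave a second proof in \cite{Wi18} by constructing surface subgroups. Garrido and Jaikin-Zapirain gave a third in \cite{GJ}, which applies to virtually free groups. Their theorem has since been extended to amalgamated factors by Wykowski \cite{Wy}, and free products have been detected among graphs of virtually free groups by Jaikin-Zapirain, Souza and Zalesski \cite{JSZ}.

Puder and Parzanchevski asked whether other families of finite groups can replace the symmetric groups. Nilpotent groups cannot: the word $x^2yx^{-1}y^{-1}$ is uniform on all of them without being primitive. Neither can solvable groups of derived length at most $n$. Indeed, on these groups $xv$ is uniform for every $v$ in the $n$th derived subgroup of $\langle x,y\rangle$, whereas $xv$ is primitive only if it is conjugate to $x$. This leaves the following case.

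\begin{question}\label{Q}
Must a tuple which is uniform on every finite solvable group extend to a basis of $F$?
\end{question}

For $k=r$, a positive answer follows from Jaikin-Zapirain's work \cite{Ja} on homomorphisms inducing isomorphisms of prosolvable completions. To our knowledge, the question has otherwise remained open, even for a single word. The usual separability arguments are unavailable, since a proper finitely generated subgroup of $F$ can be dense in the prosolvable topology.

Our starting point is the method of \cite{GJ} and \cite{Wy}, in which a factor of a splitting of the completion is realised as the kernel of a continuous derivation with values in the completed group algebra. For the full profinite completion, that algebra is a direct union of free $\Fp[F]$-modules, so the theory of Dicks and Dunwoody \cite{Di,Du} converts the derivation into a splitting of $F$. For the prosolvable completion the derivation still exists, but the algebra is not even flat (Remark~\ref{Rem::Flat}). We control the derivation instead by pairing it with cycles in solvable covers. Our first result says that such cycles exist. Write $\mathcal S$ for the class of finite groups which have a metabelian normal subgroup of index a power of $2$.

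\begin{restatable}{theorem}{MTA}\label{Thm::Homology}
Let $H\leq F$ be a finitely generated subgroup which is not a free factor. For all but finitely many primes $p$, there exists $N\trianglelefteq F$ with $F/N\in\mathcal S$ such that the natural map
\[
\bigoplus_{g\in N\backslash F/H}H_1(N\cap gHg^{-1};\Fp)\longrightarrow H_1(N;\Fp)
\]
is not injective.
\end{restatable}

We look for an element of the kernel which is an eigenvector for a finite-index subgroup. This amounts to a system of polynomial equations which, for cyclic $H$, has exactly as many equations as unknowns, so it is not clear that there is any solution. We find one in three steps. First, a quadratic form shows that the linearised system on the Cayley tree satisfies a Hall-type condition. From this we obtain a height function along which errors can be pushed both upwards and downwards. This is a version with twisted coefficients of a theorem of Kielak \cite{Ki}, and we prove it using sheaves on graphs in the spirit of Friedman \cite{Fr}. Second, we solve the polynomial system on an infinite cyclic cover, one edge at a time. Third, we make the solution periodic by means of a Frobenius automorphism, an idea due in group theory to Borisov and Sapir \cite{BS}.

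Theorem~\ref{Thm::Homology} leads to a positive answer to Question~\ref{Q}.

\begin{restatable}{theorem}{MTB}\label{Thm::Recognition}
For $w_1,\dots,w_k\in F$, the following are equivalent:
\begin{enumerate}[(a)]
\item the tuple extends to a basis of $F$;
\item for every $n$, its image extends to a basis of the free solvable group $F/F^{(n)}$;
\item it is uniform on every finite solvable group;
\item it is uniform on every finite solvable group of Fitting height at most $4$.
\end{enumerate}
\end{restatable}

Our construction yields enough cycles to treat arbitrary free factors of the completion. Throughout, $\Fh$ denotes the \emph{prosolvable} completion of $F$ and $\amalg$ the free prosolvable product.

\begin{restatable}{theorem}{MTC}\label{Thm::Factors}
If $\Fh=A\amalg B$, then $F\cap A$ is a free factor of $F$.
\end{restatable}

As an application, we show in Corollary~\ref{Cor::Surface} that the words $[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$ and $x_1^2\cdots x_g^2$ are determined up to automorphism by their distributions in finite solvable groups. With all finite groups allowed, this is due to Hanany--Meiri--Puder \cite{HMP}, Wilton \cite{Wi21} and Ascari--Fruchter \cite{AF}.

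Section~\ref{Sec::Prelim} collects what we need on graphs, derivations and correspondences. In Section~\ref{Sec::Tangent} we study the linearised system. In Section~\ref{Sec::Periodic} we solve the polynomial system and prove Theorem~\ref{Thm::Homology}. The remaining results are deduced in Section~\ref{Sec::Recognition}.

\section{Preliminaries}\label{Sec::Prelim}

\subsection{Whitehead Graphs and Flows}
A basis of $F$ identifies it with the fundamental group of an oriented rose $X$, whose universal cover we denote by $\Xt$. A \emph{cell} is a vertex or an edge, and $o(e)$ and $t(e)$ are the initial and terminal vertices of an edge $e$. The conjugacy class of a non-trivial finitely generated subgroup $H\leq F$ is represented by its \emph{core graph}, an immersion $Y\to X$ of a finite connected graph without leaves. The pullback $\Yt=Y\times_X\Xt$ is a forest whose components are indexed by $F/H$.

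A \emph{flow} over a field $\Bbbk$ is a $\Bbbk$-valued function on the edges of $\Yt$ which has zero divergence at every vertex of $\Yt$ and sums to zero on the fibre over every edge of $\Xt$. If $N\trianglelefteq F$ has finite index, then the space of $N$-invariant flows is
\begin{equation}\label{Eq::Kernel}
\Ker\big(H_1(N\backslash\Yt;\Bbbk)\to H_1(N\backslash\Xt;\Bbbk)\big).
\end{equation}
For $\Bbbk=\Fp$, this is the kernel of the map in Theorem~\ref{Thm::Homology}.

Flows are assembled from local pieces. For an edge $e$ of $\Xt$, let $V_e$ be the space of functions with sum zero on the fibre over $e$. For a vertex $x$, let $V_x\subseteq\bigoplus_{e\ni x}V_e$ consist of the functions with zero divergence at every vertex over $x$. A flow is then a family of vectors $v_x\in V_x$ whose restrictions to the spaces $V_e$ agree.

Call the $2r$ half-edges of $X$ \emph{directions}. The \emph{Whitehead graph} $\Wh(Y)$ is the bipartite graph on the vertices of $Y$ and the directions, in which each half-edge of $Y$ joins its vertex to its image. If we measure flows outwards from $x$, then $V_x$ becomes the space of functions on the edges of $\Wh(Y)$ which sum to zero around every vertex of $\Wh(Y)$. In other words, it is the cycle space of $\Wh(Y)$. The following is a form of Whitehead's cut vertex lemma (cf.\ \cite{Ge}).

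\begin{lemma}\label{Lem::Whitehead}
Suppose that $H\neq F$ and that $H$ lies in no proper free factor. There is a basis of $F$ such that:
\begin{enumerate}[(a)]
\item $Y\to X$ is surjective, $\Wh(Y)$ is connected, and all restriction maps $V_x\to V_e$ are surjective over every field;
\item some edge of $X$ has at least two preimages in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a basis which minimises the number of edges of $Y$. The map $Y\to X$ is surjective by hypothesis. For (a), it thus suffices to show that $\Wh(Y)-\eta$ is connected for every direction $\eta$, since any two edges at $\eta$ then lie on an embedded cycle.

Suppose otherwise. Let $C$ be a component of $\Wh(Y)-\eta$ which does not contain the direction opposite to $\eta$, and let $m$ be the number of edges joining $\eta$ to $C$. As $Y$ is immersed and has no leaves, $C$ contains a direction. Split the vertex of $X$ into two vertices joined by a new edge $f$. Attach the directions in $C$ to the first vertex, together with $\eta$ if $m>0$, and attach all other directions to the second. Split those vertices of $Y$ which have directions on both sides.

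If $m=0$, no vertex of $Y$ is split. Then $Y$ misses $f$, and $H$ lies in a proper free factor. If $m>0$, let $s$ be the edge containing $\eta$ and $n$ the number of its preimages. Exactly $n-m$ vertices of $Y$ are split. Since $s$ is no longer a loop, we may collapse it and its preimages. This gives a new rose, over which $H$ is represented by a graph with $m$ fewer edges than $Y$. Folding and pruning this graph contradicts minimality.

Finally, if (b) fails, then every direction is a leaf of the connected graph $\Wh(Y)$. Hence $Y$ has a single vertex and $H=F$.
\end{proof}

\subsection{Derivations of Prosolvable Groups}
A \emph{derivation} of a group $G$ in a left $G$-module is a map $f$ with $f(gh)=f(g)+gf(h)$. The next lemma is the case of trivial amalgamation in \cite[Theorem 1.1]{Wy}, transferred to prosolvable groups; see also \cite[Lemma 2.1]{GJ}.

\begin{lemma}\label{Lem::Derivation}
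If $\Fh=A\amalg B$, then for every prime $p$ there is a continuous derivation $f\colon\Fh\to\Fp[[\Fh]]$ with $\Ker(f)=A$.
\end{lemma}
\begin{proof}
The group $\Fp[[\Fh]]\rtimes\Fh$ is prosolvable, so the universal property yields a continuous derivation with $f(a)=0$ for $a\in A$ and $f(b)=b-1$ for $b\in B$. Its image in $\Fp[[\Fh/A]]$ agrees with the derivation $g\mapsto gA-A$ on $A$ and on $B$, hence everywhere. Thus $f(g)=0$ forces $g\in A$.
\end{proof}

\begin{lemma}\label{Lem::Acyclic}
Let $L$ be a free factor of $F$, and let $N\trianglelefteq L$ with $L/N$ finite and solvable. Then $H_1(N;\Fp[[\Fh]])=0$.
\end{lemma}
\begin{proof}
As $N$ is free of finite rank, $H_1(N;-)$ commutes with inverse limits. If $F/U$ is finite and solvable, then $H_1(N;\Fp[F/U])$ is a sum of copies of $H_1(N\cap U;\Fp)$. Put $N_1=(N\cap U)^p[N\cap U,N\cap U]$, and let $U'$ be the intersection of $U$ with the preimage of $N_1$ under a retraction $F\to L$. Then $F/U'$ is finite and solvable, and $N\cap U'\leq N_1$. Hence the transition map from $U'$ to $U$ is zero.
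\end{proof}

\begin{remark}\label{Rem::Flat}\normalfont
For $r\geq2$, the module $\Fp[[\Fh]]$ is not flat over $\Fp[F]$. Let $F$ act on a non-trivial simple $\Fp[A_5]$-module $M$ through an epimorphism $F\to A_5$. Every $U$ as above maps onto $A_5$, so $H_0(U;M)=0$. The non-zero finite groups $H_1(U;M)$ therefore form a surjective inverse system, whose limit is $\operatorname{Tor}_1^{\Fp[F]}(\Fp[[\Fh]],M)$.
\end{remark}

\subsection{Generic Points and Correspondences}
Points of varieties over $\Qb$ are taken in a fixed algebraically closed field of infinite transcendence degree. The \emph{locus} of a point is the smallest closed $\Qb$-subvariety containing it. A point of an irreducible variety is \emph{generic} if its locus is the whole variety. In characteristic zero, the rank of the differential of a morphism at a generic point equals the dimension of its image.

In positive characteristic we need the following theorem of Hrushovski \cite{Hr}, of which Varshavsky gave a geometric proof in \cite{Va}.

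\begin{theorem}\label{Thm::Frobenius}
Let $C$ and $W$ be irreducible varieties over $\Fpb$, with $W$ defined over $\mathbb F_q$, and let $c_0,c_1\colon C\to W$ be dominant morphisms. For all sufficiently large $n$, there exists $a\in C(\Fpb)$ with $c_1(a)=\operatorname{Frob}_{q^n}(c_0(a))$.
\end{theorem}

Applying the theorem to open subsets of $C$, we see that these points are Zariski dense in $C$ as $n$ varies.

\section{The Tangent Sheaf of the Generic Flow}\label{Sec::Tangent}
In this section, $Y\to X$ is an immersion of a finite graph, not necessarily connected, into a rose with at least one edge. We assume that
\begin{equation}\label{Eq::Standing}
\text{every $V_e$ is non-zero and every map $V_x\to V_e$ is surjective.}
\end{equation}

For a finite subtree $S\subseteq\Xt$, let $V_S$ be the space of families $(v_x)_{x\in S}$ over $\Qb$ which agree on the edges of $S$. By \eqref{Eq::Standing}, the restriction $V_{S'}\to V_S$ is surjective whenever $S\subseteq S'$. Let $K$ be the union of the function fields of the affine spaces $V_S$. The group $F$ acts on $K$, and the coordinate functions form a flow $\psi$ over $K$, the \emph{generic flow}. It satisfies $g(\psi(i))=\psi(gi)$ for every edge $i$ of $\Yt$.

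A \emph{sheaf} $T$ consists of a finite-dimensional $K$-vector space $T_c$ for each cell $c$ of $\Xt$, and a linear map $T_x\to T_e$, written $\xi\mapsto\xi|_e$, for each endpoint $x$ of each edge $e$. Its \emph{coboundary} is
\[
\delta\colon\bigoplus_xT_x\to\bigoplus_eT_e,\qquad(\delta\xi)_e=\xi_{t(e)}|_e-\xi_{o(e)}|_e.
\]
If $N\leq F$ has finite index, an \emph{$N$-sheaf} is a sheaf with a compatible action of $N$ by semilinear maps $T_c\to T_{nc}$. We then put
\[
\chi(T)=\sum_{x\in N\backslash V(\Xt)}\dim T_x-\sum_{e\in N\backslash E(\Xt)}\dim T_e,
\]
and call the sum of all the dimensions occurring here the \emph{size} of $T$. A \emph{grading} along a homomorphism $\Phi\colon N\to\Z^i$ is a decomposition into subsheaves $T=\bigoplus_{\lambda\in\Z^i}T^\lambda$ with $nT^\lambda=T^{\lambda+\Phi(n)}$. We allow $i=0$.

\begin{definition}
A graded $N$-sheaf is \emph{Hall} if $\chi(Q)\geq0$ for each of its graded quotient $N$-sheaves $Q$.
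\end{definition}

The \emph{tangent sheaf} is the $F$-sheaf $\mathcal T$ with $\mathcal T_c=V_c(K)/K\psi_c$, where $\psi_c$ is the restriction of the generic flow.

\begin{proposition}\label{Prop::Hall}
The tangent sheaf is Hall.
\end{proposition}
\begin{proof}
Fix a vertex $x$ and measure flows outwards from $x$. Let $e$ be an edge at $x$, and let $\psi_1,\dots,\psi_n$ be the values of $\psi$ on its fibre, so that $\sum\psi_i=0$. Then
\[
\mathcal T_e^*=\Big\{\xi\in K^n:\sum_i\psi_i\xi_i=0\Big\}\Big/K(1,\dots,1),
\]
and $q_e(\xi)=\sum_i\psi_i\xi_i^2$ is a well-defined quadratic form on this space.

We claim that $q_e$ is anisotropic. By \eqref{Eq::Standing}, the field $K$ is a field of rational functions in a set of variables which includes $\psi_1,\dots,\psi_{n-1}$. Given a non-zero class $\xi$, we may arrange that $\xi_n=0$ and, after scaling, that all $\xi_i$ are polynomials. In a fixed monomial order, the leading exponents of the non-zero terms $\psi_i\xi_i^2$ are distinct modulo $2$. They cannot cancel, which proves the claim.

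Next, let $\mathcal R$ be the kernel of $\bigoplus_{e\ni x}\mathcal T_e^*\to\mathcal T_x^*$. An element of $\mathcal R$ is represented by a function $\xi$ on the edges of $\Wh(Y)$ which annihilates $V_x$, so it is a combination of the equations defining $V_x$. Thus its value on an edge joining a vertex $y$ of $Y$ to a direction $\eta$ has the form $\alpha(y)+\gamma(\eta)$. By changing representatives we may assume that $\gamma=0$. As $\psi$ has zero divergence,
\[
\sum_{e\ni x}q_e(\xi)=\sum_y\alpha(y)^2\sum_{i\ni y}\psi_i=0.
\]
Hence $\mathcal R$ is totally isotropic for the orthogonal sum of the forms $q_e$.

Now let $Q$ be a quotient $F$-sheaf of $\mathcal T$. By the claim, the subspace $\bigoplus_{e\ni x}Q_e^*$ is non-degenerate, so its intersection with $\mathcal R$ has at most half its dimension. Its image in $\mathcal T_x^*$ lies in $Q_x^*$, and therefore $\dim Q_x\geq\frac12\sum_{e\ni x}\dim Q_e$. Each orbit of edges occurs twice at $x$, so $\chi(Q)\geq0$.
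\end{proof}

We next show that a Hall sheaf can be degenerated along any character without losing the Hall property. The optimisation in the proof resembles the one used by Hirai \cite{Hi} to compute degrees of Dieudonn\'e determinants.

\begin{lemma}\label{Lem::Filtration}
Let $T$ be a Hall $N$-sheaf graded along $\Phi$, and let $\varphi\colon N\to\Z$ be a homomorphism. There is a descending filtration $(T^{\geq j})_{j\in\Z}$ by graded subsheaves, running from $T_c$ to $0$ at each cell $c$, such that $nT^{\geq j}=T^{\geq j+\varphi(n)}$ and the $N$-sheaf $\gr T$, graded along $(\Phi,\varphi)$, is Hall.
\end{lemma}
\begin{proof}
Choose an integer-valued function $h$ on cells with $h(nc)=h(c)+\varphi(n)$. Let $b$ be an integer bounding $|h(x)-h(e)|$ for all incident pairs. Given a filtration which is equivariant as in the statement, list the numbers $j-h(c)$, each with multiplicity $\dim T_c^{\geq j}/T_c^{\geq j+1}$, as $c$ runs over orbit representatives. Denote those coming from vertices by $a_1,\dots,a_u$ and those coming from edges by $m_1,\dots,m_v$.

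We consider only filtrations with all $a_i\leq0$. One such filtration places $T_x$ in degree $h(x)$ and $T_e$ in degree $h(e)+b$. For every $j$, the spaces $T_x^{\geq h(x)+j}$ and $T_e^{\geq h(e)+j-b}$ form a graded $N$-subsheaf. The Hall property gives
\[
\#\{i:a_i<j\}\geq\#\{i:m_i+b<j\}.
\]
Summing over $j\leq0$, we obtain $-\sum a_i\geq-\sum(m_i+b)$. So the integer $\sum m_i-\sum a_i$ is at least $-bv$, and we may choose a filtration which minimises it.

Suppose that $\gr T$ has a graded $N$-subsheaf $U=\bigoplus_jU^j$ whose quotient $Q$ satisfies $\chi(Q)<0$. Replace each $T^{\geq j}$ by the preimage of $U^j\subseteq T^{\geq j}/T^{\geq j+1}$. At each cell $c$, this lowers $\dim Q_c$ of the listed numbers by one and leaves the others unchanged. The condition $a_i\leq0$ is preserved, while $\sum m_i-\sum a_i$ changes by $\chi(Q)$. This contradicts minimality.
\end{proof}

Given a non-zero homomorphism $\varphi\colon N\to\Z$, a \emph{height function} is a map $h\colon V(\Xt)\to\Z$ with $h(nx)=h(x)+\varphi(n)$. We extend it to edges by $h(e)=h(o(e))$. We write $B(x,R)$ for the full subgraph on the vertices within distance $R$ of $x$.

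\begin{proposition}\label{Prop::Escape}
There exist $N\trianglelefteq F$ of index a power of $2$, a non-zero homomorphism $\varphi\colon N\to\Z$ with height function $h$, and an integer $R\geq1$ with the following property. For every edge $e$, every $\beta\in\mathcal T_e$ and either sign, there is $\xi\in\bigoplus_x\mathcal T_x$ supported in $B(o(e),R)$ such that $\delta\xi-\beta$ is supported on edges $e'$ with $\pm(h(e')-h(e))>0$.
\end{proposition}
\begin{proof}
Let $d$ be the size of $\mathcal T$. As $F$ is residually a finite $2$-group, there is a chain $F=N_0>N_1>\dots>N_l=N$ of normal subgroups of $F$, each of index $2$ in its predecessor, such that $l\geq1$ and $N\backslash\Xt$ has girth greater than $d$. Since $N_i$ is free, $N_{i+1}=\varphi_i^{-1}(2\Z)$ for some $\varphi_i\colon N_i\to\Z$.

Starting from $T(0)=\mathcal T$, we construct $N_i$-sheaves $T(i)$, graded along the homomorphism $(\varphi_0,\dots,\varphi_{i-1})$, with two properties: $T(i)$ is Hall, and each graded piece generates an $N_i$-subsheaf of size at most $d$. Given $T(i)$, apply Lemma~\ref{Lem::Filtration} to $\varphi_i$. The $N_i$-sheaf $\gr T(i)$ has both properties. Let $T(i+1)$ be its restriction to $N_{i+1}$.

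To check the two properties for $T(i+1)$, split it into two parts according to the parity of the last coordinate of the degree. These parts are preserved by $N_{i+1}$ and exchanged by any $n\in N_i-N_{i+1}$. If $S$ is a graded $N_{i+1}$-subsheaf or quotient of one part, then $S\oplus nS$ is a graded $N_i$-subsheaf or quotient of $\gr T(i)$, with the same size and the same value of $\chi$ as $S$. Both properties follow.

\textbf{Claim:} The coboundary $\delta_0$ of $T(l)$ is surjective.

The cells on which a graded piece $T(l)^\lambda$ is non-zero project to at most $d$ cells of $N\backslash\Xt$, and these contain no cycle. Hence each component of the support of $T(l)^\lambda$, with respect to incidence, is finite and disjoint from its non-trivial $N$-translates. Suppose that $\delta_0$ is not surjective on such a component. Then some non-zero family of functionals $(\gamma_e)$ on its edge spaces annihilates the image.

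Let $S$ be the finite forest spanned by the edges with $\gamma_e\neq0$. Define a quotient $Q$ by dividing each edge space by $\Ker(\gamma_e)$, and each vertex space by the common kernel of the functionals $\xi\mapsto\gamma_e(\xi|_e)$. At a vertex $x$ of $S$ these functionals have signed sum zero, so $\dim Q_x\leq\deg_S(x)-1$. The translates of $Q$ form a graded quotient $N$-sheaf of $T(l)$ with
\[
\chi\leq\sum_{x\in V(S)}(\deg_S(x)-1)-|E(S)|=|E(S)|-|V(S)|<0.
\]
This contradiction proves the claim.

The successive filtrations combine to a filtration of $\mathcal T$ indexed by $\Z^l$ in the lexicographic order. Split it on representatives of the $N$-orbits of cells, and translate the splittings by $N$. This identifies each $\mathcal T_c$ with $T(l)_c$ in such a way that $\delta-\delta_0$ is a sum of maps raising degrees by vectors from a finite set $\Sigma_+$ of lexicographically positive vectors. Repeating the construction with the characters $-\varphi_i$ gives a second splitting and a second finite set $\Sigma_-$.

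Let $\omega(\lambda)=\sum_{i=0}^{l-1}M^{l-i}\lambda_i$. For a large integer $M$, this functional is positive on $\Sigma_+\cup\Sigma_-$, and $\varphi=\omega\circ(\varphi_0,\dots,\varphi_{l-1})$ is non-zero on $N$. Choose a height function $h$ for $\varphi$. By the claim, every element of $\bigoplus_e\mathcal T_e$ whose $\omega$-degrees in the first splitting are at least $j$ is congruent, modulo the image of $\delta$, to one whose $\omega$-degrees are at least $j+1$. The $\omega$-degrees occurring in $\mathcal T_e$ differ from $h(e)$ by a bounded amount. Thus finitely many iterations move any $\beta\in\mathcal T_e$ onto edges higher than $e$. The second splitting moves it onto lower edges. There are finitely many $N$-orbits of edges and each $\mathcal T_e$ has finite dimension, so a single $R$ suffices.
\end{proof}

\section{Periodic Flows and Solvable Covers}\label{Sec::Periodic}
We keep the assumption \eqref{Eq::Standing} and the data $N,\varphi,h,R$ of Proposition~\ref{Prop::Escape}. Let $b\geq1$ be an integer bounding the difference in height between adjacent vertices, and put
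\[
\rho=3R+2,\qquad\rho'=(\rho+R)\big(1+b(R+1)\big)+1.
\]
Replace $N$ by a smaller normal subgroup of index a power of $2$ such that $N\backslash\Xt$ has girth greater than $2\rho'+1$, and restrict $\varphi$ to it. This does not affect $h$, $R$ or $b$. The function $h$ descends to the infinite cyclic cover $Z=\Ker(\varphi)\backslash\Xt$, in which all balls of radius at most $\rho'$ are trees.

The spaces $V_c$ also descend to $Z$. Put $P_e=\mathbb P(V_e)$, and let $P_x\subseteq\mathbb P(V_x)$ be the dense open set on which all the restrictions to edges are non-zero. For a finite subgraph $\Lambda\subseteq Z$, define the variety
\[
\Sol(\Lambda)=\Big\{a\in\prod_{x\in V(\Lambda)}P_x\;:\;a_{o(e)}|_e=a_{t(e)}|_e\text{ for all }e\in E(\Lambda)\Big\}.
\]
At a point $a$, the tangent spaces of the varieties $P_x$ and $P_e$ are related by a coboundary map $\delta_a$ on $\Lambda$. If $\delta_a$ is surjective, then $\Sol(\Lambda)$ is smooth at $a$, with tangent space $\Ker(\delta_a)$. We shall use two observations.

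\begin{enumerate}[(A)]
\item If $\Lambda$ is a forest, then $\Sol(\Lambda)$ is a product of dense open subsets of the spaces $\mathbb P(V_S)$, one for each component $S$. In particular, it is smooth and irreducible. If a subgraph $\Lambda_0$ meets each component in a connected or empty set, then $\Sol(\Lambda)\to\Sol(\Lambda_0)$ is a dominant submersion.
\item Let $a\in\Sol(\Lambda)$ and $e\in E(\Lambda)$. Suppose that $a$ restricts to a generic point on the component $S$ of $\Lambda\cap B(o(e),R+1)$ containing $e$. Then the conclusion of Proposition~\ref{Prop::Escape} holds for $\delta_a$ at $e$.
\end{enumerate}

The first follows from \eqref{Eq::Standing}. For the second, lift $S$ to $\Xt$. The generic flow gives a generic point of $\Sol(S)$, at which the tangent spaces are the $\mathcal T_c$, and we may restrict the vectors $\xi$ of Proposition~\ref{Prop::Escape} to $S$. Solvability of these linear equations does not depend on the choice of generic point or of the field containing it. Finally, extend $\xi$ by zero. Every edge of $\Lambda$ touching its support lies in $S$, so no further error arises.

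Call $a\in\Sol(\Lambda)$ \emph{$s$-generic} if it restricts to a generic point of $\Sol(\Lambda\cap B)$ for every ball $B$ of radius $s$ in $Z$. Our first lemma increases the radius of genericity. The second spends this gain in order to add an edge.

\begin{lemma}\label{Lem::Bootstrap}
If $\Sol(\Lambda)$ has an $(R+1)$-generic point, then it has a $\rho$-generic point.
\end{lemma}
\begin{proof}
Let $a$ be $(R+1)$-generic, and let $\beta$ be a tangent vector at an edge $e$ of $\Lambda$. Apply (B) repeatedly with the positive sign. After $j$ rounds, the remaining error is supported on edges $e'$ with
\begin{equation}\label{Eq::Cone}
h(e')\geq h(e)+j\quad\text{and}\quad d(o(e'),o(e))\leq j(R+1).
\end{equation}
Since $\Lambda$ is finite, the process ends with a solution of $\delta_a\xi=\beta$. Hence $\Sol(\Lambda)$ is smooth at $a$.

Fix a ball $B=B(x,\rho)$. Suppose that $h(e)\geq h(x)$ and that the support of this solution meets $B$. Then some $e'$ and $j$ as in \eqref{Eq::Cone} satisfy $d(o(e'),x)\leq\rho+R$. It follows that $j\leq b(\rho+R)$, and so $d(o(e),x)<\rho'$. When $h(e)<h(x)$, the same argument applies with the negative sign. Thus, whenever $d(o(e),x)\geq\rho'$, the equation $\delta_a\xi=\beta$ has a solution which vanishes on $B$.

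Now take a tangent vector to $\Sol(\Lambda\cap B)$ at the restriction of $a$. Extend it to $\Lambda\cap B(x,\rho')$ using (A), and then by zero to all of $\Lambda$. Its coboundary is supported on edges with $d(o(e),x)\geq\rho'$, so it can be corrected to an element of $\Ker(\delta_a)$ without being changed on $B$. Therefore $\Sol(\Lambda)\to\Sol(\Lambda\cap B)$ is a submersion at $a$. The unique irreducible component through $a$ thus dominates $\Sol(\Lambda\cap B)$ for every $B$, and its generic points are $\rho$-generic.
\end{proof}

\begin{lemma}\label{Lem::Glue}
For every finite subgraph $\Lambda\subseteq Z$, the variety $\Sol(\Lambda)$ has a $\rho$-generic point.
\end{lemma}
\begin{proof}
We induct on the number of edges. If there are none, take a generic point of $\prod P_x$. Otherwise, let $e$ be an edge of maximal height. Remove its interior to obtain $\Lambda_0$, and let $a\in\Sol(\Lambda_0)$ be $\rho$-generic.

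Put $B=B(o(e),\rho)$ and $I=B(o(e),R)$. Consider the smooth irreducible varieties
\[
S=\Sol(\Lambda\cap B)\subseteq S_0=\Sol(\Lambda_0\cap B),
\]
and let $\pi$ be the projection which forgets the coordinates at the vertices of $I$. We claim that $\pi(S)$ is dense in $\pi(S_0)$.

Let $q$ be a generic point of $S$, and let $\zeta$ be tangent to $S_0$ at $q$. On $\Lambda\cap B$, the coboundary $\delta_q\zeta$ is supported on $e$. No edge of $\Lambda$ is higher than $e$, so (B) provides $\xi$ supported in $I$ with $\delta_q\xi=\delta_q\zeta$. Then $\zeta-\xi$ is tangent to $S$ and has the same projection as $\zeta$. Hence $\pi|_S$ and $\pi|_{S_0}$ have the same rank at $q$.

The point $q$ need not be generic in $S_0$. However, $\pi|_{S_0}$ is a product of maps indexed by the components of $\Lambda_0\cap B$, and by (A) the point $q$ is generic in each factor separately. So the rank of $\pi|_{S_0}$ at $q$ is its generic rank. As the characteristic is zero, $\pi(S)$ and $\pi(S_0)$ have the same dimension, which proves the claim.

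The restriction of $a$ to $B$ is generic in $S_0$. By the claim, we may choose the generic point $q\in S$ so that it agrees with $a$ outside $I$. Replacing $a$ by $q$ on $I$ gives a point $a'\in\Sol(\Lambda)$. A ball of radius $R+1$ which meets $I$ lies in $B$, and $a'$ is generic on it by (A). On a ball which misses $I$, neither the graph nor the point has changed. Thus $a'$ is $(R+1)$-generic, and Lemma~\ref{Lem::Bootstrap} completes the induction.
\end{proof}

We now drop the assumption \eqref{Eq::Standing}. Call a flow \emph{periodic} if it is invariant under a normal subgroup of $F$ with quotient in $\mathcal S$.

\begin{proposition}\label{Prop::Periodic}
Let $Y\to X$ be as in Lemma~\ref{Lem::Whitehead}. For all but finitely many primes $p$, each space $V_x(\Fp)$ is spanned by restrictions of periodic flows over $\Fp$.
\end{proposition}
\begin{proof}
Delete from $X$ the edges which have a single preimage, and delete those preimages from $Y$. Flows vanish on these edges, so $V_x$ is unchanged. The remaining rose carries a non-trivial free factor $F_0$ and satisfies \eqref{Eq::Standing}. By means of a retraction $F\to F_0$, any regular cover of this rose embeds in a regular cover of $X$ with the same deck group, and a cycle in \eqref{Eq::Kernel} extends by zero. We may therefore assume \eqref{Eq::Standing} and use the notation above. Since translates of periodic flows are periodic, it suffices to treat one vertex $x$.

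Choose a deck transformation $\tau$ of $Z\to N\backslash\Xt$ which raises heights by some $m\geq b$. Divide the vertices of $Z$ into the finite blocks $h^{-1}[jm,(j+1)m)$, which we identify using $\tau$. Every edge lies within two consecutive blocks. A solution of all the edge equations on $Z$ is thus a sequence $(a_j)_{j\in\Z}$ of points of a fixed variety, in which consecutive terms satisfy a fixed system of equations over $\Z$.

Consider the solutions on $Z$ whose coordinate at each vertex $y$ is generic in $P_y$. Their types over $\Qb$, which record the polynomial equations that they satisfy, form a compact metrisable space in the constructible topology. This space is non-empty by Lemma~\ref{Lem::Glue} and compactness, so it carries a $\tau$-invariant probability measure. There are only countably many possibilities for the locus of $a_0$, and one of them, say $W$, has positive measure. By Poincar\'e recurrence, there exist such a solution and $l\geq1$ for which $a_0$ and $a_l$ both have locus $W$.

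Let $C$ be the locus of $(a_0,\dots,a_l)$. It is irreducible, its first and last projections dominate $W$, and it dominates $P_x$ for a vertex $x$ of the zeroth block. These varieties are defined over a number field, and geometric irreducibility and dominance persist under reduction at all but finitely many primes. Fix such a reduction, of characteristic $p$. By Theorem~\ref{Thm::Frobenius}, a dense set of points $(a_0,\dots,a_l)\in C(\Fpb)$ satisfy $a_l=\sigma(a_0)$ for some power $\sigma$ of the Frobenius automorphism. In particular, their $x$-coordinates lie in no hyperplane of $\mathbb P(V_x)$.

Extend such a point by the rule $a_{j+l}=\sigma(a_j)$. The edge equations are defined over $\Fp$, so this gives a solution on all of $Z$. Its coordinates lie in a finite field $\Bbbk$, so it is invariant under a power of $\tau$. Its pullback to $\Xt$ is therefore invariant under a finite-index subgroup $N'$ with $\Ker(\varphi)\leq N'\leq N$.

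Since $\Xt$ is a tree and all restrictions to edges are non-zero, this pullback lifts to a flow $z$ over $\Bbbk$, unique up to a scalar. Hence $N'$ acts on $z$ through a character $N'\to\Bbbk^\times$. The kernel of this character has finite index in $F$ and contains the second derived subgroup of $N$, so the quotient of $F$ by its normal core lies in $\mathcal S$. Thus periodic flows over $\Fpb$ span $V_x(\Fpb)$. By \eqref{Eq::Kernel}, each of them is a linear combination of periodic flows over $\Fp$, and the result follows.
\end{proof}

\MTA*
\begin{proof}
Let $L$ be the smallest free factor of $F$ containing $H$, so that $1\neq H\neq L$. Apply Lemma~\ref{Lem::Whitehead} and Proposition~\ref{Prop::Periodic} to $H\leq L$. Since $V_x\neq0$, for almost all $p$ we obtain a regular cover of a rose for $L$, with deck group in $\mathcal S$, for which \eqref{Eq::Kernel} is non-zero. Extend the basis of $L$ to a basis of $F$. A retraction $F\to L$ embeds our cover in a regular cover of the larger rose with the same deck group, and \eqref{Eq::Kernel} remains non-zero.
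\end{proof}

\section{Recognition of Free Factors}\label{Sec::Recognition}
We now compare the flows of Section~\ref{Sec::Periodic} with derivations. For Theorem~\ref{Thm::Recognition} the derivations come from a counting argument, and for Theorem~\ref{Thm::Factors} they come from Lemma~\ref{Lem::Derivation}.

\MTB*
\begin{proof}
The implications $(a)\Rightarrow(b)\Rightarrow(c)\Rightarrow(d)$ are clear. Assume $(d)$ and put $H=\langle w_1,\dots,w_k\rangle$. A relation among the $w_i$ would be a law in every finite $2$-group, so they form a basis of $H$. It remains to show that $H$ is a free factor.

Let $Q=F/N$ belong to $\mathcal S$, let $p$ be a prime, and put $M=\Fp[Q]$. The group $G=M\rtimes Q$ has Fitting height at most $4$. By uniformity, exactly $|Q|^r|M|^{r-k}$ homomorphisms $F\to G$ send every $w_i$ into the subgroup $Q$.

On the other hand, the lifts of a homomorphism $\theta\colon F\to Q$ to $G$ correspond to the derivations of $F$ in $M$, with $F$ acting through $\theta$. Evaluation at the $w_i$ is a linear map $J_\theta\colon M^r\to M^k$, and a lift sends every $w_i$ into $Q$ precisely when its derivation lies in $\Ker(J_\theta)$. Hence
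\[
\sum_{\theta\colon F\to Q}|\Ker(J_\theta)|=|Q|^r|M|^{r-k}.
\]
Each of the $|Q|^r$ terms is at least $|M|^{r-k}$, so every $J_\theta$ is surjective.

Taking $\theta$ to be the quotient map, we find that every derivation of $H$ in $M$ extends to $F$. Thus $H^1(F;M)\to H^1(H;M)$ is surjective. By Shapiro's lemma, its dual is the map in Theorem~\ref{Thm::Homology}, which is therefore injective. As $N$ and $p$ were arbitrary, $H$ is a free factor.
\end{proof}

\MTC*
\begin{proof}
Let $H\leq F\cap A$ be finitely generated, and let $L$ be the smallest free factor of $F$ containing $H$. It suffices to show that $L\leq A$. Indeed, $F\cap A$ is then a directed union of free factors, and equals one of them because chains of free factors have bounded length.

We may assume that $H\neq L$. Choose $Y\to X$ for $H\leq L$ as in Lemma~\ref{Lem::Whitehead}, and a prime $p$ as in Proposition~\ref{Prop::Periodic}. Lemma~\ref{Lem::Derivation} provides a derivation $f\colon\Fh\to\Fp[[\Fh]]$ with kernel $A$. As $f(H)=0$, the value $f(g)$ for $g\in L$ depends only on $gH$. We may thus regard $f$ as a function on $\Yt$ which is constant on components and satisfies $f(gi)=f(g)+gf(i)$ for $g\in L$ and cells $i$ of $\Yt$.

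Let $z$ be a periodic flow over $\Fp$, invariant under $N\trianglelefteq L$ with $L/N\in\mathcal S$. For an edge $e$ of $\Xt$, put
\[
u(e)=\sum_{i\text{ over }e}z(i)f(i)\in\Fp[[\Fh]].
\]
Since $z$ sums to zero on each fibre, $u(ne)=nu(e)$ for all $n\in N$. Since $z$ has zero divergence and $f$ is constant on components, $u$ has zero divergence. So $u$ is a $1$-cycle on the graph $N\backslash\Xt$ with local coefficients in $\Fp[[\Fh]]$. By Lemma~\ref{Lem::Acyclic}, it is zero.

The restrictions of periodic flows span $V_e$, which consists of all functions with sum zero on the fibre over $e$. Hence $f$ is constant on the fibre over each edge. As $\Wh(Y)$ is connected, $f$ is constant on the fibre over each vertex. As $Y\to X$ is surjective, the constants at adjacent vertices agree. Thus $f$ is constant on $\Yt$, which means that $f(L)=0$ and $L\leq A$.
\end{proof}

\begin{corollary}\label{Cor::Surface}
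Let $x_1,\dots,x_r$ be a basis of $F$. Let $u$ be either $[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$ with $2\leq2g\leq r$, or $x_1^2\cdots x_g^2$ with $1\leq g\leq r$. If $w\in F$ has the same distribution as $u$ in every finite solvable group, then some automorphism of $F$ sends $u$ to $w$.
\end{corollary}
\begin{proof}
By \cite[Proposition 3.2]{GJ}, an isomorphism between closed subgroups of $\Fh$ extends to an automorphism provided that corresponding homomorphisms to finite solvable groups have equally many extensions to $\Fh$. Clearly $w\neq1$, so the closures of $\langle u\rangle$ and $\langle w\rangle$ are both isomorphic to $\widehat\Z$. We obtain an automorphism $\alpha$ of $\Fh$ with $\alpha(u)=w$.

Let $L_u$ and $L_w$ be the smallest free factors containing $u$ and $w$. Their closures are their prosolvable completions, and are free factors of $\Fh$. Theorem~\ref{Thm::Factors} gives $L_w\leq\alpha(\overline{L_u})$, so by symmetry $\alpha(\overline{L_u})=\overline{L_w}$. In particular, $L_u$ and $L_w$ have the same rank, and $\langle w\rangle\neq L_w$.

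For $\langle u\rangle\leq L_u$, the space \eqref{Eq::Kernel} is the second homology of a closed connected surface, so it has dimension at most one. For a solvable cover with deck group $Q$, this space is dual to the cokernel of the restriction map on $H^1(-;\Fp[Q])$, which depends only on the pair of completions. The same bound therefore holds for all solvable covers associated to $\langle w\rangle\leq L_w$.

Choose a basis of $L_w$ as in Lemma~\ref{Lem::Whitehead}. Any two periodic flows are defined on a common solvable cover, so Proposition~\ref{Prop::Periodic} gives $\dim V_x\leq1$. Hence each letter occurs at most twice in the cyclic word $w$. No letter occurs exactly once, since $w$ is not primitive. As the Whitehead graph is connected, attaching a disc to the rose along $w$ produces a closed surface. By the classification of surfaces, $w$ is a standard surface word in some basis of $L_w$. It is of orientable type precisely when it is a law in all finite abelian groups, so it has the same type as $u$.
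\end{proof}

\end{document}
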